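\documentclass[12pt]{amsart}
\usepackage[margin=.9in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{\bar{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Self-similar bodies beyond the affine normal flow]
{On the uniqueness and stability of self-similar convex bodies beyond the affine normal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convex bodies in $\R^n$ that shrink homothetically under the flow by the power $1/(1-p)$ of the Gauss curvature solve the isotropic $L_p$-Minkowski problem. They are known to be balls for $-n<p<1$, and ellipsoids for $p=-n$, the case of the affine normal flow. We treat $p<-n$ in every dimension $n\geq3$. Without any symmetry assumption, the ball is the only solution for $-n-c\sqrt{n/\log n}\leq p<-n$, whereas other solutions exist for every $p\leq-n-C\sqrt{n\log n}$. Thus uniqueness continues past the affine exponent, but in high dimensions it ends long before the ball bifurcates at $p=-2n-3$. We also prove stability with the optimal, linear rate. For $p=-n$ this says that a body with almost constant affine support function is almost an ellipsoid, which answers a question of Ivaki.
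\end{abstract}

\maketitle

\section{Introduction}

We work in $\R^n$, with unit ball $B$, volume $V$ and $\omega_n=V(B)$. Convex bodies are compact and have interior points. We write $\mathcal{F}$ for the class of smooth convex bodies of positive curvature that contain the origin in their interior.

A sharp geometric inequality raises two kinds of questions. One may ask which bodies are extremal, or almost extremal. One may also ask which bodies solve, or almost solve, its Euler--Lagrange equation. The second question concerns all critical points, and it is the one that arises in the study of curvature flows.

For the affine isoperimetric inequality, stability of the extremals was proved by K.J. B\"or\"oczky \cite{B} for $n\geq3$. An estimate of optimal order for origin-symmetric bodies is due to K.J. B\"or\"oczky, K. Patsalos and C. Saroglou \cite{BPS}. In the plane, M.N. Ivaki \cite{I1} obtained stability of the $p$-affine isoperimetric inequality for origin-symmetric bodies by using the affine normal flow to reduce it to a statement of the second kind: if the affine support function is almost constant, then the body is almost an ellipse. He later asked whether this statement holds for all bodies in $\mathcal F$ in every dimension \cite[Question 2]{I2}, and proved it in the plane and, in higher dimensions, in a local form. In this paper we answer that question, and we show that the rigidity behind it extends well beyond the affine normal flow.

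Let $s=s_K$ be the support function of $K$, viewed as a $1$-homogeneous function on $\R^n$, and let $K^\circ=\{s\leq1\}$ be the polar body. We denote by $\bn$, $\bar\Delta$ and $du$ the connection, the Laplacian and the measure of $\Sp$. For $K\in\mathcal F$, the surface area measure and the affine support function are
$$dS_K=f_K\,du,\qquad f_K=\det(\bn^2s+sI),\qquad \sigma=s f_K^{\frac1{n+1}}.$$
The isotropic case of the $L_p$-Minkowski problem of E. Lutwak \cite{L1} is the equation
\begin{equation}\label{e:main}
s^{1-p}f_K=1\qquad\text{on }\Sp.
\end{equation}
For $p<1$ its solutions are, up to dilation, the bodies that shrink homothetically to the origin when their boundary moves with normal speed $\mathcal K^{\alpha}$, where $\mathcal K$ is the Gauss curvature and $\alpha=1/(1-p)$. The affine normal flow is the case $p=-n$. Throughout we write
$$p=-n-\gamma,$$
so that (\ref{e:main}) reads $\sigma^{n+1}=s^{-\gamma}$.

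For $p=-n$ the solutions are origin-centered ellipsoids, by classical work of W. Blaschke, A. Deicke and E. Calabi; see \cite{Br,A1}. For $p=0$, uniqueness of the ball was Firey's problem, which B. Andrews \cite{A2} solved in $\R^3$. S. Brendle, K. Choi and P. Daskalopoulos \cite{BCD} proved that the ball is the only solution for all $-n<p<1$ in every dimension. Other proofs were given by C. Saroglou \cite{Sa} and by M.N. Ivaki and E. Milman \cite{IM}.

In the supercritical range $p<-n$, the planar solutions were classified by Andrews \cite{A4}: the disk is the only one exactly when $p\geq-7$. In higher dimensions he constructed other solutions for very negative $p$ \cite{A3}. The linearization of (\ref{e:main}) at the ball is $\bar\Delta+n-p$. Below $-n$ it first degenerates at $p=-2n-3$, which equals $-7$ in the plane. This makes $-2n-3<p<-n$ the natural candidate for the range of uniqueness. That range has been studied under additional hypotheses, by S.-Z. Du \cite{Du} for bodies with many symmetries, and by Y. Wan \cite{W} under an eigenvalue bound on the unknown body. To our knowledge, unconditional uniqueness was not known for any $p<-n$ when $n\geq3$.

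We determine the length of the range of uniqueness up to a factor of order $\log n$.

\begin{theorem}[Main Theorem]\label{t:main}
There are absolute constants $c_0,C_0>0$ with the following property. Let $n\geq3$ and $p=-n-\gamma$.
\begin{enumerate}
\item[(i)] If $0<\gamma\leq c_0\sqrt{n/\log n}$, then $B$ is the only solution of (\ref{e:main}) in $\mathcal F$.
\item[(ii)] If $\gamma\geq C_0\sqrt{n\log n}$, then (\ref{e:main}) has an origin-symmetric solution in $\mathcal F$ that is not a ball.
\end{enumerate}
\end{theorem}

In particular, the threshold $\gamma=n+3$ suggested by the linearization and by the planar case is wrong in high dimensions, even in its order of magnitude. We do not determine the exact threshold in any dimension $n\geq3$.

The uniqueness is stable, and so is the characterization of ellipsoids at $\gamma=0$. Let $d_{\mathcal H}$ denote the Hausdorff distance.

\begin{theorem}[Stability]\label{t:stab}
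Let $n\geq3$, $0\leq\gamma\leq c_0\sqrt{n/\log n}$ and $p=-n-\gamma$. There are $\varepsilon_{n,p},C_{n,p}>0$ such that, if $K\in\mathcal F$ and
$$\max_{\Sp}|s^{1-p}f_K-1|\leq\varepsilon\leq\varepsilon_{n,p},$$
then
$$d_{\mathcal H}(TK,B)\leq C_{n,p}\,\varepsilon.$$
Here $T$ is the identity if $\gamma>0$, and a suitable element of $SL(n)$ if $\gamma=0$.
\end{theorem}

For $\gamma=0$ the hypothesis is $|\sigma^{n+1}-1|\leq\varepsilon$, so this answers Ivaki's question. The bodies with $s=1+\varepsilon Y$, where $Y$ is a spherical harmonic of degree three, show that the linear rate is optimal.

To prove part (i) of the main theorem, we show that the matrix $H=D^2(s^2/2)$ is constant. As in F. Brickell's proof of Deicke's theorem \cite{Br}, we differentiate $\log\det H$ twice. For $\gamma>0$ the new term has the wrong sign for the maximum principle, so we absorb it by using two Poincar\'e inequalities for the same distribution of directions. The first is the local Brunn--Minkowski inequality of $K$, which is also the main tool of \cite{IM}. The second is a Euclidean inequality on $K^\circ$ with the weight $|y|^\gamma$. We derive it from B. Klartag's bound in the Kannan--Lov\'asz--Simonovits problem \cite{K} and the slicing theorem of B. Klartag and J. Lehec \cite{KL}. An identity of Kazdan--Warner type, of the kind found by K.-S. Chou and X.-J. Wang \cite{CW}, supplies the position of $K^\circ$ needed for this. The weight is harmless until $\gamma$ is about $\sqrt n$. After that it can concentrate on a thin spike of $K^\circ$, and this observation leads to part (ii).

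\section{Uniqueness and stability beyond the affine exponent}

From now on $n\geq3$ and $N=n+\gamma=-p$. For $y\neq0$ we put
$$u=y/|y|,\qquad P=I-u\otimes u,\qquad h=s(u).$$
For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. Given a convex body $L$, we write $\E_0$ and $\Var_0$ for the mean and the variance with respect to the uniform probability measure on $L$. We write $\E$ and $\Var$ for those of the probability measure on $L$ with density proportional to $|y|^\gamma$.

If $L=K^\circ$, then $y=s(y)u/h$. Polar coordinates show that $s(y)$ and $u$ are independent under $\E$, and that $u$ has density proportional to $h^{-N}$.

For $K\in\mathcal F$, the matrix $H=D^2(s^2/2)=Ds\otimes Ds+sD^2s$ is positive definite and $0$-homogeneous. It satisfies
\begin{equation}\label{e:H}
Hy=sDs,\qquad \langle Hu,u\rangle=h^2,\qquad PHu=h\bn h,\qquad \det H=\sigma(u)^{n+1}.
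\end{equation}

The letters $c,C$ denote positive constants that may change from line to line. They are absolute, except in Section \ref{s:stab}. We fix a large absolute integer $n_0$ first and a small $c_0\leq1$ afterwards. In the estimates for $n\geq n_0$ the constants $c,C$ do not depend on $n_0$, and they never depend on $c_0$.

\subsection{Preliminaries}
The first two lemmas are known.

\begin{lemma}[Regularity]\cite{Ca,CW}\label{l:reg}
If a convex body $K$ has the origin in its interior and $dS_K=\beta s^{p-1}du$ for some $\beta>0$, then $K\in\mathcal F$.
\end{lemma}

\begin{lemma}[Local Brunn--Minkowski inequality]\cite{KM,IM}\label{l:BM}
Let $K\in\mathcal F$, and let $F$ be a smooth function on $\Sp$ with $\int Fs\,dS_K=0$. Then
$$(n-1)\int F^2s\,dS_K\leq\int s^2\big\langle(\bn^2s+sI)^{-1}\bn F,\bn F\big\rangle\,dS_K.$$
\end{lemma}

\begin{lemma}[Controlling the Hessian]\label{l:hess}
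Let $\gamma\geq0$, let $K\in\mathcal F$ be a dilate of a solution of (\ref{e:main}), and let $L=K^\circ$. Then
$$(n-1)\,\E|H-\E H|^2\leq\gamma\,\E|H-h^2I|^2+\gamma(N-2)\,\E|PHu|^2.$$
In particular, if $\gamma=0$, then $K$ is an origin-centered ellipsoid.
\end{lemma}

\begin{proof}
Let $(H^{ij})=H^{-1}$. For a smooth $0$-homogeneous function $F$ put
$$\mathcal LF=s^2H^{ij}F_{ij},\qquad \Gamma(F)=s^2H^{ij}F_iF_j.$$
Inverting $H$ blockwise along $\R u\oplus u^\perp$ gives $\Gamma(F)=s\langle(\bn^2s+sI)^{-1}\bn F,\bn F\rangle$ on $\Sp$. The measure $s\,dS_K=h^{-n}\det H\,du$ is proportional to $h^{-N}du$. Hence Lemma \ref{l:BM} says that
\begin{equation}\label{e:BM}
(n-1)\Var F\leq\E\,\Gamma(F).
\end{equation}

Next, $\E\,\mathcal LF=0$. Indeed, the vector field $Y=(\cof H)DF$ is orthogonal to $Ds$, because $H^{-1}Ds=y/s$. The cofactor matrix of a Hessian is divergence free, so
$$\operatorname{div}(s^{2-n}Y)=s^{-n}\det H\,\mathcal LF.$$
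The field $s^{2-n}Y$ is homogeneous of degree $1-n$, and therefore its divergence has integral zero over $\Sp$.

The equation gives $\log\det H=\gamma\log|y|-\gamma\log s+\text{const}$. Differentiating twice and writing $x=Ds$, we obtain
$$\mathcal LH=Q+\gamma\big[h^2(I-2u\otimes u)-H+2x\otimes x\big],\qquad
Q_{ab}=s^2\tr\big(H^{-1}\partial_aH\,H^{-1}\partial_bH\big).$$
The matrix $Q$ is positive semidefinite. Since $H\geq x\otimes x$, we also have $\langle Hx,x\rangle\geq|x|^4\geq h^4$. Consequently
$$\tfrac12\mathcal L|H|^2=\sum_{a,b}\Gamma(H_{ab})+\tr(H\mathcal LH)\geq\sum_{a,b}\Gamma(H_{ab})-\gamma\big(|H|^2-h^2\tr H\big).$$
Taking means and using (\ref{e:BM}),
$$(n-1)\E|H-\E H|^2\leq\gamma\,\E|H-h^2I|^2+\gamma\,\E\big[h^2(\tr H-nh^2)\big].$$
Finally, $\tr H-nh^2=\bar\Delta(h^2/2)$, and
$$\int h^{2-N}\bar\Delta(h^2/2)\,du=(N-2)\int h^{-N}|h\bn h|^2du.$$
The claim now follows from (\ref{e:H}).
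\end{proof}

\begin{lemma}[Integral identities]\label{l:id}
Let $\gamma>0$, let $A\neq0$ be an $n\times n$ matrix, and let $K$ be a convex body with the origin in its interior such that $dS_K=|Au|^\gamma s^{p-1}du$. Then $A$ is invertible. If $A$ is a multiple of $I$, then on $L=K^\circ$ the field $X=Hy$ satisfies
\begin{equation}\label{e:id}
\E[u\otimes u]=\frac In,\qquad \E[PX\otimes y]=0,\qquad \E y=0,\qquad \E X=-\frac{\gamma}{n-1}\E[PX].
\end{equation}
\end{lemma}

\begin{proof}
Since $S_K$ is absolutely continuous, $s$ is differentiable $S_K$-almost everywhere. The divergence theorem on $K$ gives
\begin{equation}\label{e:div}
\int Ds\otimes u\,dS_K=V(K)I.
\end{equation}
Let $w(y)=|Ay|^\gamma$, which lies in $W^{1,1}_{loc}(\R^n)$. Integration by parts gives
$$\int_{\R^n}we^{-s}Ds\otimes y\,dy=\int_{\R^n}e^{-s}(wI+Dw\otimes y)\,dy.$$
By polar coordinates and (\ref{e:div}), the left side is a multiple of $I$. Hence so is $\int e^{-s}Dw\otimes y\,dy$, whose trace is $\gamma\int we^{-s}dy>0$. As $Dw$ takes its values in the range of $A^t$, the matrix $A$ is invertible.

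Let $A$ be a multiple of $I$, so that $K\in\mathcal F$ by Lemma \ref{l:reg}. Then $Dw\otimes y=\gamma w\,u\otimes u$, which gives the first identity. Since $Ds=hu+\bn h$, formula (\ref{e:div}) reads $\E[u\otimes u]+\E[h^{-1}\bn h\otimes u]=I/n$. The second identity follows, because $PX\otimes y=s(y)^2h^{-1}\bn h\otimes u$. The third is the relation $\int u\,dS_K=0$.

For the last one, apply $\int\bn F\,du=(n-1)\int Fu\,du$ to $F=h^{1-N}$. This gives $(1-N)\E\bn h=(n-1)\E[hu]$, and hence $\E Ds=-\frac{\gamma}{n-1}\E\bn h$. It remains to note that $X=s(y)Ds$ and $PX=s(y)\bn h$.
\end{proof}

For fixed $\gamma>0$, we call a convex body $L$ \emph{balanced} if $\E[u\otimes u]=I/n$. This property is invariant under dilations.

\begin{lemma}[Balanced position]\label{l:pos}
The function $A\mapsto\int_L|Ay|^\gamma dy$ has compact sublevel sets in $SL(n)$. Its minimizer is unique up to left multiplication by a rotation, and $A$ is a minimizer if and only if $AL$ is balanced.
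\end{lemma}

\begin{proof}
The function is bounded below by a positive multiple of $\|A\|^\gamma$. Let $M\neq0$ be symmetric and traceless. For almost every $y$, the function $t\mapsto|e^{tM}y|^\gamma$ is log-convex, analytic and nonconstant, and therefore strictly convex. Hence $t\mapsto\int_{AL}|e^{tM}y|^\gamma dy$ is strictly convex. Its derivative at $0$ is $\gamma\int_{AL}|y|^\gamma\langle Mu,u\rangle dy$. The claims follow from the polar decomposition.
\end{proof}

We collect what we need about the uniform measure on a convex body.

\begin{theorem}[Uniform measures]\label{t:unif}
Let $L\subset\R^n$ be a convex body with centroid $m$ and covariance matrix $\Cov$.
\begin{enumerate}
\item[(a)] \cite{K} For $F\in W^{1,2}(L)$ we have $\Var_0F\leq C\log n\,\|\Cov\|\,\E_0|DF|^2$. Consequently \cite{GM}, for $1$-Lipschitz $F$, the probability that $|F-\E_0F|>t$ is at most $C\exp\big(-ct/\sqrt{\|\Cov\|\log n}\big)$.
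\item[(b)] \cite{KL} $V(L)^{1/n}\geq c(\det\Cov)^{1/(2n)}$.
\item[(c)] \cite{KLS} $L\subseteq m+\sqrt{n(n+2)}\Cov^{1/2}B$.
\item[(d)] \cite{Bo,La} For every $e\in\R^n$ we have $\E_0\langle y,e\rangle^4\leq C(\E_0\langle y,e\rangle^2)^2$. Moreover, $\exp\E_0\log|y|\geq c(\E_0|y|^2)^{1/2}$.
\end{enumerate}
\end{theorem}

Put $\Sigma=\Sigma(L)=\E_0[y\otimes y]=\Cov+m\otimes m$. If $0\in L$, then (c) gives
$$\det\Sigma=(1+\langle\Cov^{-1}m,m\rangle)\det\Cov\leq(n+1)^2\det\Cov.$$
So by (b),
\begin{equation}\label{e:vol}
V(L)^{1/n}\geq c(\det\Sigma)^{1/(2n)}.
\end{equation}

\begin{lemma}[Controlling the weight]\label{l:shell}
Let $n\geq n_0$ and $0<\gamma\leq c_0\sqrt{n/\log n}$. Suppose that $0\in L$ and $\frac12I\leq\Sigma\leq2I$, and put $\rho=|y|/\sqrt{\tr\Sigma}$. Then for $-2\leq a\leq\gamma$,
$$\tfrac12\leq\E_0\rho^a\leq\tfrac32,\qquad \tfrac12\Sigma\leq\E_0[\rho^a\,y\otimes y]\leq\tfrac32\Sigma.$$
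\end{lemma}

\begin{proof}
Let $\tau=\sqrt{(\log n)/n}$ and $k=\gamma+2$. The choice of $n_0$ and $c_0$ makes $k\tau$ as small as we wish. The function $\rho$ is $\sqrt{2/n}$-Lipschitz and $\E_0\rho^2=1$. By Theorem \ref{t:unif}(a), $|\E_0\rho-1|\leq C\tau^2$, and $|\rho-1|>t$ has probability at most $Ce^{-ct/\tau}$. For $0\leq a\leq k$ we have $|\rho^a-1|\leq e^{k|\rho-1|}-1$, and hence
$$(\E_0|\rho^a-1|^4)^{1/4}\leq Ck\tau.$$
For $-2\leq a<0$ we have $|\rho^a-1|\leq\rho^{-2}|\rho^2-1|$. By (\ref{e:vol}), the event $\rho\leq t$ has probability at most $(Ct)^n$, so $\E_0\rho^{-8}\leq C$. Thus $(\E_0|\rho^a-1|^2)^{1/2}\leq Ck\tau$ for all $-2\leq a\leq\gamma$. The Cauchy--Schwarz inequality and Theorem \ref{t:unif}(d) finish the proof.
\end{proof}

The next lemma does not use equation (\ref{e:main}).

\begin{lemma}[Weighted inequalities]\label{l:ineq}
Let $0<\gamma\leq c_0\sqrt{n/\log n}$, and let $L$ be balanced with $0\in L$. After a dilation of $L$, the following hold.
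\begin{enumerate}
\item[(a)] $\E[y\otimes y]\leq CI$.
\item[(b)] $\E[F^2/|y|^2]\leq Cn^{-1}\E F^2+Cn^{-2}\E|DF|^2$ for Lipschitz $F$.
\item[(c)] $\Var F\leq C\log n\,\E|DF|^2$ for Lipschitz $F$.
\item[(d)] For every symmetric matrix $A$ there is an $a\in\R$ with $|A-aI|^2\leq C\,\E|PAy|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: after a dilation, $cI\leq\Sigma\leq CI$.}
Let first $n\geq n_0$, and put $L_0=\Sigma(L)^{-1/2}L$. For a symmetric matrix $S$ with $\frac12I\leq S\leq2I$ define
$$\Theta(S)=\frac{(\tr S^{-1})^{1-\gamma/2}}{V(L_0)}\int_{L_0}|S^{-1/2}y|^{\gamma-2}\,y\otimes y\,dy.$$
We have $\Sigma(S^{-1/2}L_0)=S^{-1}$. Lemma \ref{l:shell}, applied to $S^{-1/2}L_0$ with $a=\gamma-2$, gives $\frac12I\leq\Theta(S)\leq\frac32I$. By Brouwer's theorem $\Theta$ has a fixed point $S$, and for this $S$ the body $S^{-1/2}L_0$ is balanced. By Lemma \ref{l:pos} it differs from $L$ by a rotation and a dilation. So we may assume that $\frac12I\leq\Sigma(L)\leq2I$. Lemma \ref{l:shell} with $a=\gamma$ then gives
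\begin{equation}\label{e:cov}
\tfrac16I\leq\E[y\otimes y]\leq6I\qquad(n\geq n_0).
\end{equation}

If $n<n_0$, we may assume that $\gamma\leq1$, and we dilate so that $\tr\Sigma=n$. In Lemma \ref{l:pos}, compare $I$ with $(\det\Sigma)^{1/(2n)}\Sigma^{-1/2}$. Together with Jensen's inequality and Theorem \ref{t:unif}(d), this gives
$$c\sqrt n\leq(\E_0|y|^\gamma)^{1/\gamma}\leq\sqrt n\,(\det\Sigma)^{1/(2n)}.$$
Since $n$ is bounded, it follows that $cI\leq\Sigma\leq CI$. Moreover $L\subseteq CB$ by Theorem \ref{t:unif}(c).

In both cases (a) holds, and $V(L)^{1/n}\geq c$ by (\ref{e:vol}).

\emph{Step 2: a Hardy inequality for the uniform measure.}
Let $R=2\sqrt{\tr\Sigma}$ and $L'=L\cap RB$. Then $V(L')\geq\frac34V(L)\geq V(2rB)$ with $r=c\sqrt n$. For a nonempty compact set $E\subseteq L\cap rB$ and $0<t<1$ we have $(1-t)E+tL'\subseteq L\cap(E+2RtB)$. The Brunn--Minkowski inequality therefore gives, for small $\delta>0$,
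$$V\big(L\cap(E+\delta B)\big)^{1/n}\geq V(E)^{1/n}+\kappa\,\delta\,\omega_n^{1/n},\qquad \kappa=\frac r{2R}\geq c.$$
Thus the boundary measure of $E$ relative to $L$ is at least $\kappa$ times the surface area of a ball of the same volume.

Let $G$ be Lipschitz on $L$ and vanish outside $rB$, and let $G^*$ be the symmetric decreasing rearrangement of $|G|\mathbf 1_L$. The usual coarea proof of the P\'olya--Szeg\H{o} inequality now yields $\kappa^2\int|DG^*|^2\leq\int_L|DG|^2$. By Hardy's inequality in $\R^n$,
$$\int_L\frac{G^2}{|y|^2}\leq\int_{\R^n}\frac{(G^*)^2}{|y|^2}\leq\frac{4}{\kappa^2(n-2)^2}\int_L|DG|^2.$$
We apply this to $\chi G$, where $G$ is any Lipschitz function and $\chi$ is a $(2/r)$-Lipschitz cutoff that equals $1$ on $\frac r2B$ and $0$ outside $rB$. Since $|y|^{-2}\leq4/r^2$ outside $\frac r2B$, we get
\begin{equation}\label{e:hardy}
\E_0[G^2/|y|^2]\leq Cn^{-1}\E_0G^2+Cn^{-2}\E_0|DG|^2.
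\end{equation}
By density this holds for all $G\in W^{1,2}(L)$.

\emph{Step 3: inserting the weight.}
We use a standard perturbation argument; compare \cite{AS}. For Lipschitz $F$, let $G=F|y|^{\gamma/2}/(\E_0|y|^\gamma)^{1/2}$. Then $G\in W^{1,2}(L)$, $\E_0G^2=\E F^2$, and
\begin{equation}\label{e:grad}
\E_0|DG|^2\leq2\E|DF|^2+\tfrac12\gamma^2\E[F^2/|y|^2].
\end{equation}
Substitute this into (\ref{e:hardy}). As $\gamma/n\leq c_0$, the last term can be absorbed, and (b) follows.

To prove (c), add a constant to $F$ so that $\E_0G=0$. By Theorem \ref{t:unif}(a), (\ref{e:grad}) and (b),
$$\E F^2\leq C\log n\,\E|DF|^2+C\frac{\gamma^2\log n}{n}\E F^2.$$
The last coefficient is at most $Cc_0^2\leq\frac12$, which proves (c).

\emph{Step 4: proof of (d).}
If $M=A-aI$, then $PAy=PMy$. For $n\geq n_0$, choose $a$ so that $F=\langle My,y\rangle$ satisfies $\E F=0$. By (b) and (c),
$$\E\langle My,u\rangle^2=\E[F^2/|y|^2]\leq C\frac{\log n}{n}\E|My|^2\leq\tfrac12\E|My|^2.$$
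Hence $\E|PMy|^2\geq\frac12\E|My|^2\geq\frac1{12}|M|^2$ by (\ref{e:cov}).

For $n<n_0$, choose $a$ so that $\tr M=0$. Since $L\subseteq CB$ and $V(L)\geq c$, the body $L$ contains a ball $\mathcal D$ of radius $c$. As $\gamma\leq1$, we have $\E|PMy|^2\geq c\int_{\mathcal D}|y||PMy|^2dy$. This integral vanishes only if all nonzero points of $\mathcal D$ are eigenvectors of $M$, which forces $M=0$. By compactness it is at least $c|M|^2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of (i)]
Let $K\in\mathcal F$ solve (\ref{e:main}). By Lemma \ref{l:id}, the body $L=K^\circ$ is balanced. We dilate $K$ so that Lemma \ref{l:ineq} applies to $L$. Lemma \ref{l:hess} and the identities (\ref{e:id}) remain valid. Put
$$A=\E H,\qquad \mathcal V=\E|H-A|^2,\qquad U=X-Ay,\qquad Z=X-ay,$$
where $X=Hy=D(s^2/2)$, and $a$ is given by Lemma \ref{l:ineq}(d). The fields $U$ and $Z$ are Lipschitz, with $DU=H-A$ and $DZ=H-aI$.

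The second identity in (\ref{e:id}) gives
$$0=\E\langle PX,Ay\rangle=\E\langle PU,PAy\rangle+\E|PAy|^2.$$
Hence $\E|PAy|^2\leq\E|U|^2$. By Lemma \ref{l:ineq}(d) and (a),
\begin{equation}\label{e:AZ}
|A-aI|^2\leq C\,\E|U|^2,\qquad \E|Z|^2\leq C\,\E|U|^2.
\end{equation}
Since $PX=PZ$, the last two identities in (\ref{e:id}) give $\E U=-\frac\gamma{n-1}\E[PZ]$. Applying Lemma \ref{l:ineq}(c) to each component of $U$, we find
$$\E|U|^2\leq C\mathcal V\log n+\frac{\gamma^2}{(n-1)^2}\E|Z|^2.$$
By (\ref{e:AZ}) the last term can be absorbed. Since $\E|H-aI|^2=\mathcal V+|A-aI|^2$, it follows that
\begin{equation}\label{e:Z}
\E|Z|^2+\E|H-aI|^2\leq C\mathcal V\log n.
\end{equation}
By (\ref{e:H}) we have $|Z|^2/|y|^2=|PHu|^2+(h^2-a)^2$. So Lemma \ref{l:ineq}(b) and (\ref{e:Z}) yield
$$n\,\E\big[|PHu|^2+(h^2-a)^2\big]\leq C\mathcal V\log n.$$

We insert these bounds into Lemma \ref{l:hess}, using $N\leq2n$:
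$$(n-1)\mathcal V\leq2\gamma\,\E|H-aI|^2+2\gamma n\,\E\big[(h^2-a)^2+|PHu|^2\big]\leq C\gamma\,\mathcal V\log n\leq Cc_0n\,\mathcal V.$$
For small $c_0$ this forces $\mathcal V=0$. Then $Z=0$ by (\ref{e:Z}), so $h^2=a$ and $K$ is an origin-centered ball. The only such ball that solves (\ref{e:main}) is $B$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $d\hat u=du/(n\omega_n)$. For an origin-symmetric convex body $K$ define
$$\Phi(K)=\left(\frac{V(K)}{\omega_n}\right)^{\frac1n}\left(\int s_K^{-N}d\hat u\right)^{\frac1N},\qquad \Psi(K)=\min_{T\in SL(n)}\Phi(TK).$$
With $A=T^{-t}$ we have
\begin{equation}\label{e:polar}
\int s_{TK}^{-N}d\hat u=\frac N{n\omega_n}\int_{K^\circ}|Ay|^\gamma dy=\int s_K^{-N}|Au|^\gamma d\hat u,
\end{equation}
so the minimum exists by Lemma \ref{l:pos}.

\emph{Step 1: for every $\gamma>0$, the maximum of $\Psi$ yields a solution.}
The function $\Psi$ is $GL(n)$-invariant and upper semicontinuous. By John's theorem it attains its maximum. Let $K$ be any maximizer, placed so that $\Phi(K)=\Psi(K)$.

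Let $\varphi$ be even and continuous on $\Sp$. For small $|t|$, let $K_t$ be the largest convex body whose support function is at most $s_K+t\varphi$, and put
$$F(t,A)=\left(\frac{V(K_t)}{\omega_n}\right)^{\frac Nn}\int(s_K+t\varphi)^{-N}|Au|^\gamma d\hat u.$$
Let $A_t\in SL(n)$ be a positive definite minimizer of $F(t,\cdot)$. Since $F(t,A)/F(0,A)\to1$ uniformly in $A$ as $t\to0$, Lemma \ref{l:pos} shows that $A_t$ exists and tends to $I$. By (\ref{e:polar}),
$$F(t,A_t)\leq\Psi(K_t)^N\leq\Psi(K)^N\leq F(0,A_t).$$
By Aleksandrov's variational lemma \cite[Section 7.5]{Sch}, $V(K_t)$ has derivative $\int\varphi\,dS_K$ at $t=0$. Dividing $F(t,A_t)-F(0,A_t)\leq0$ by $t$ and letting $t\to0$ from both sides, we get $\partial_tF(0,I)=0$. That is,
$$\frac{\int\varphi\,dS_K}{nV(K)}=\frac{\int\varphi s_K^{-N-1}du}{\int s_K^{-N}du}.$$
Both measures are even, so $dS_K=\beta s_K^{p-1}du$ with $\beta>0$. By Lemma \ref{l:reg}, a dilate of $K$ is a solution of (\ref{e:main}) in $\mathcal F$. Since $\Phi=1$ for origin-centered balls, it remains to find a body with $\Psi>1$.

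\emph{Step 2: high dimensions.}
Let $b=\sqrt{2(\log n)/n}$. Suppose that $b\leq\frac1{10}$, which implies $n>200$, and that $\gamma\geq20\sqrt{n\log n}$. Consider
$$K=B\cap\{|x_1|\leq b\},\qquad K^\circ=\operatorname{conv}(B\cup\{\pm e_1/b\}).$$
The standard bound for spherical caps gives
$$V(K)/\omega_n\geq1-2e^{-nb^2/2}=1-2/n\geq e^{-3/n}.$$
We claim that (\ref{e:polar}) is at least $e^{\gamma/(5n)}$ for every $A\in SL(n)$. Let $\lambda_i$ be the eigenvalues of $A^tA$.

If some $\lambda_i\leq\frac14$, then $|A|^2=n+\sum(\lambda_i-1-\log\lambda_i)\geq n+\frac12$. Since $s_K\leq1$ on $\Sp$, Jensen's inequality shows that (\ref{e:polar}) is at least
$$\int|Au|^\gamma d\hat u\geq\left(1+\frac1{2n}\right)^{\gamma/2}\geq e^{\gamma/(5n)}.$$
Otherwise $|Ay|\geq|y|/2$ for all $y$. The body $K^\circ$ contains the cylinder
$$\{(y_1,y')\in\R\times\R^{n-1}:\ 4\leq y_1\leq5,\ |y'|\leq1-5b\},$$
on which $|Ay|\geq2$. As $\omega_{n-1}\geq\omega_n$ and $\gamma\geq14bn$, the quantity (\ref{e:polar}) is at least
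$$2^\gamma(1-5b)^{n}\geq2^\gamma e^{-7bn}\geq e^{(\log2-1/2)\gamma}\geq e^{\gamma/(5n)}.$$
This proves the claim. Since $n>30$ and $\gamma>30$, we conclude that
$$N\log\Psi(K)\geq\frac{\gamma}{5n}-\frac{3(n+\gamma)}{n^2}>0.$$

\emph{Step 3: the remaining dimensions.}
Only finitely many $n$ are left. Fix one of them, and let $K$ be a cube. As $\gamma\to\infty$, the number $\Phi(TK)$ increases to $(V(K)/\omega_n)^{1/n}/\min_{\Sp}s_{TK}$. This limit exceeds $1$, because $TK$ is not a ball. So the compact sets $\{T\in SL(n):\Phi(TK)\leq1\}$ decrease with $\gamma$ and have empty intersection. They are therefore empty for all large $\gamma$. Choosing $C_0\geq20$ large enough completes the proof.
\end{proof}

\begin{remark}
Step 1 and part (i) show that $\Psi\leq1$ for $0<\gamma\leq c_0\sqrt{n/\log n}$, with equality only for ellipsoids. For $q\geq1$, the $q$-affine isoperimetric ratio is at most $V(K)V(K^\circ)$ \cite{L2}. Hence, for origin-symmetric $K$, the inequality studied in \cite{I1} holds with a remainder factor:
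$$\left(\frac{\Omega_q^{n+q}(K)}{n^{n+q}V^{n-q}(K)}\right)^{\frac1q}\leq V(K)V(K^\circ)\leq\omega_n^2\max_{T\in SL(n)}\frac{\int s_{TK}^{-n}\,d\hat u}{\big(\int s_{TK}^{-N}d\hat u\big)^{n/N}}.$$
Here $\Omega_q$ is the $q$-affine surface area. The maximum is less than $1$ unless $K$ is an ellipsoid. By Steps 2 and 3, the second inequality fails for some $K$ when $\gamma\geq C_0\sqrt{n\log n}$.
\end{remark}

\begin{remark}
The logarithm in part (i) comes only from Theorem \ref{t:unif}(a). With a dimension-free constant in that inequality, the same proof gives uniqueness for $0<\gamma\leq c\sqrt n$.
\end{remark}

\subsection{Proof of the stability theorem}\label{s:stab}
In this section the constants may depend on $n$ and $p$.

\begin{proof}
Suppose that the theorem fails. Then there are bodies $K_j\in\mathcal F$ such that $g_j=s_{K_j}^{1-p}f_{K_j}$ satisfies $\varepsilon_j:=\max|g_j-1|\to0$, while $d_{\mathcal H}(TK_j,B)>j\varepsilon_j$ for every admissible $T$. We assume that $\varepsilon_j\leq\frac12$, and we pass to subsequences freely.

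\emph{Step 1: the origin stays well inside.}
Let $L=K_j^\circ$. The relation $\int u\,dS_{K_j}=0$ means that
\begin{equation}\label{e:bary}
\int_L y\,g_j(u)|y|^\gamma dy=0.
\end{equation}
Fix a unit vector $e$, and put $b=s_L(e)$ and $b'=s_L(-e)$. Suppose that $b'\leq b$. Choose $y_0\in L$ with $\langle y_0,e\rangle=b$. On $L_1=\frac34y_0+\frac14L\subseteq L$ we have $\langle y,e\rangle\geq b/2$.

Let $R=\max_L|y|$. The diameter of $L_1$ is at least $R/4$, so some $y_1\in L_1$ has $|y_1|\geq R/8$. Then $|y|\geq R/16$ on $\frac{31}{32}y_1+\frac1{32}L_1$, and hence $\int_{L_1}|y|^\gamma dy\geq c\int_L|y|^\gamma dy$. Now (\ref{e:bary}) gives $b'\geq cb$.

Thus $cL\subseteq L\cap(-L)$. By John's theorem there are matrices $A_j$ of positive determinant such that $K_j'=A_j^tK_j$ satisfies $cB\subseteq K_j'\subseteq B$.

\emph{Step 2: convergence to the ball.}
We have $s_{K_j'}(y)=s_{K_j}(A_jy)$. The last formula in (\ref{e:H}) therefore gives
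$$s_{K_j'}^{1-p}f_{K_j'}=\beta_j(1+o(1))|\hat A_ju|^\gamma,\qquad \hat A_j=\frac{A_j}{\|A_j\|},\qquad \beta_j=(\det\hat A_j)^2\|A_j\|^{2n+\gamma},$$
uniformly on $\Sp$. The surface areas of the $K_j'$ are bounded above and below, and hence so are the $\beta_j$. Let $K_j'\to K'$, $\hat A_j\to\hat A$ and $\beta_j\to\beta$. Surface area measures are weakly continuous, so
$$dS_{K'}=\beta|\hat Au|^\gamma s_{K'}^{p-1}du.$$

If $\gamma>0$, then $\hat A$ is invertible by Lemma \ref{l:id}. So $A_j$ converges to an invertible matrix, and $K_j$ converges to a body that has the origin in its interior and satisfies $dS=s^{p-1}du$. By Lemma \ref{l:reg} and Theorem \ref{t:main}(i), this body is $B$.

If $\gamma=0$, then $K'$ is an origin-centered ellipsoid by Lemmas \ref{l:reg} and \ref{l:hess}, and $(\det A_j)^2\to\beta$. So suitable $SL(n)$-images of $K_j$ converge to an origin-centered ball. Since $\varepsilon_j$ is $SL(n)$-invariant, this ball is $B$. We replace $K_j$ by an $SL(n)$-image that minimizes $\int(s-1)^2du$. Then still $K_j\to B$, because convergence of support functions in $L^2$ implies uniform convergence. Minimality gives
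\begin{equation}\label{e:orth}
\int(s_{K_j}-1)\langle Ds_{K_j},Mu\rangle\,du=0\qquad\text{for all symmetric traceless }M.
\end{equation}

\emph{Step 3: linearization.}
In both cases put $\delta_j=d_{\mathcal H}(K_j,B)$, so that $\delta_j\to0$ and $\varepsilon_j/\delta_j\to0$. On $\Sp$ define
$$v_j=\frac{s_{K_j}-1}{\delta_j},\qquad W_j=\bn^2v_j+v_jI.$$
Then $\max|v_j|=1$, $I+\delta_jW_j>0$, and uniformly on $\Sp$,
\begin{equation}\label{e:lin}
\det(I+\delta_jW_j)=1+\delta_j\big((p-1)v_j+o(1)\big).
\end{equation}
The arithmetic-geometric mean inequality gives $\bar\Delta v_j\geq-C$. As $\bar\Delta v_j$ has integral zero, it is bounded in $L^1$. Hence $\int|\bn v_j|^2du\leq C$, and we may assume that $v_j\to v$ in $L^2$.

Let $a_j=\int_0^1\cof(I+t\delta_jW_j)\,dt$. We claim that $a_j\to I$ in $L^1$. The function $\delta_j\tr W_j-\log\det(I+\delta_jW_j)$ is nonnegative, and its integral tends to zero. So $\delta_jW_j\to0$ and $a_j\to I$ in measure. Moreover $a_j>0$, and $\int\tr a_j\,du\to\int\tr I\,du$ by the continuity of quermassintegrals, applied to $(1-t)B+tK_j$. The claim follows from Scheff\'e's lemma.

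The tensor $a_j$ is divergence free. Hence, for smooth $\varphi$,
$$\int\varphi\,\frac{\det(I+\delta_jW_j)-1}{\delta_j}\,du=\int\varphi\tr(a_jW_j)\,du=\int v_j\tr\big(a_j(\bn^2\varphi+\varphi I)\big)du.$$
Passing to the limit with (\ref{e:lin}), we find $\bar\Delta v+(2n+\gamma)v=0$. There is no eigenvalue of $-\bar\Delta$ in $(2n,3n+3)$, so $v=0$ if $\gamma>0$. If $\gamma=0$, then $v=\langle Mu,u\rangle$ with $M$ symmetric and traceless. Since $Ds_{K_j}\to u$ uniformly, (\ref{e:orth}) again gives $v=0$. Thus $v_j\to0$ in $L^2$.

\emph{Step 4: excluding concentration.}
Choose $u_j\in\Sp$ with $|v_j(u_j)|=1$. If $v_j(u_j)=1$, then $\bar\Delta v_j\geq-C$ and the mean value inequality give $\int v_j^2du\geq c$.

If $v_j(u_j)=-1$, we use the argument of Aleksandrov, Bakelman and Pucci. For $z\in\Sp$ with $\langle z,u_j\rangle\geq\frac12$, let $u$ be any minimum point of $v_j+1-\langle z,\cdot\rangle$ on $\Sp$. The minimum is at most $-\frac12$. So at $u$ we have
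$$v_j\leq-\tfrac12,\qquad \langle z,u\rangle\geq\tfrac12,\qquad \bn v_j=Pz,\qquad \bn^2v_j\geq-I.$$
In particular $W_j\geq-2I$ at $u$, and then (\ref{e:lin}) forces $W_j\leq CI$ there. The map
$$u\mapsto\bn v_j+\sqrt{1-|\bn v_j|^2}\,u$$
therefore has a uniformly bounded differential on the compact set of these minimum points. It sends this set onto the cap $\{\langle z,u_j\rangle\geq\frac12\}$. By the area formula, the set $\{v_j\leq-\frac12\}$ has measure at least $c$.

In either case $\int v_j^2du\geq c$, which contradicts Step 3.
\end{proof}

\end{document}
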